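\documentclass{amsart}

\usepackage{amssymb, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\vv}{\langle v \rangle}
\newcommand{\ol}{\overline}
\def\O{\Omega}
\def\p{\partial}
\def\a{\alpha}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Stationary Boltzmann flow past an obstacle]
{Existence of stationary Boltzmann flows past an obstacle at arbitrary Mach and Knudsen numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
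We study the stationary Boltzmann equation for hard spheres outside a bounded convex body in $\R^3$. The surface of the body emits a prescribed distribution and may reflect any fraction less than one of the incident molecules. For every Maxwellian, we construct a renormalized solution with locally finite energy which tends to it at infinity. The stream may be subsonic, sonic or supersonic, the body and the boundary data may be large, and the collision kernel is not truncated. We first solve approximate problems in bounded domains by the velocity averaging lemma. We then bound the renormalized collision terms by the entropy production and the least eigenvalue of the momentum flux. Together with a gain of integrability for velocity averages, this shows that the region where the gas differs from the stream has bounded volume, however large the domain is. A monotonicity argument along characteristics gives the convergence of the approximations.
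\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction} \label{sec:intro}

Let $\cO \subset \R^3$ be a bounded convex domain with $C^1$ boundary and let $\O := \R^3 \setminus \ol{\cO}$. The subject of this article is the exterior problem
\begin{equation} \label{BVP}
\begin{cases}
v \cdot \nabla_x F = Q(F, F) &\mbox{ in } \O \times \R^3,\\
F = F_0 + \a \cR F &\mbox{ on } \Gamma^-,
\end{cases}
\end{equation}
with the condition that $F(x, \cdot)$ tends, as $|x| \to \infty$, to a given Maxwellian
\[
M(v) := \frac{\rho_\infty}{(2 \pi T_\infty)^{3/2}} e^{-\frac{|v - U|^2}{2 T_\infty}}, \quad \rho_\infty > 0, \quad T_\infty > 0, \quad U \in \R^3.
\]
The molecules are hard spheres. Thus $Q(F, F) = Q^+(F, F) - Q^-(F, F)$, where $Q^-(F, F) := \nu_F F$ and
\begin{gather*}
Q^+(F, G)(v) := \int_{\R^3} \int_{S^2} F(v') G(v_*')\, w\,d\omega dv_*, \quad \nu_F(v) := \int_{\R^3} F(v_*)\, w\,dv_*,\\
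w := |v - v_*|, \quad v' := \frac{v + v_*}{2} + \frac{w}{2} \omega, \quad v_*' := \frac{v + v_*}{2} - \frac{w}{2} \omega.
\end{gather*}
Here $d\omega$ is the uniform probability measure on $S^2$. With $n = n(z)$ the unit normal pointing out of $\O$, we put
\[
\Gamma^\pm := \{ (z, v) \in \p \O \times \R^3 \mid \pm n \cdot v > 0 \}, \quad d\xi := |n \cdot v|\,d\sigma_z dv,
\]
where $d\sigma_z$ is the surface measure. The operator $\cR$ is Maxwell's reflection law
\[
\cR F(z, v) := (1 - \iota(z)) F(z, v - 2 (n \cdot v) n) + \iota(z) M_z(v) \int_{n \cdot u > 0} F(z, u)\, n \cdot u\,du,
\]
with $M_z(v) := (2 \pi T(z)^2)^{-1} e^{-|v|^2/(2T(z))}$. The functions $\iota$ and $T$ are measurable, $0 \leq \iota \leq 1$, and $T$ lies between two positive constants. For $\a = 0$ we have the incoming boundary condition. For $0 < \a < 1$ we have the usual model of a surface with condensation coefficient $1 - \a$; see \cite{Sone}.

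The flow past a body is a basic problem of rarefied gas dynamics. Ukai and Asano constructed a solution for small $|U|$ in \cite{UA1} and proved its stability in \cite{UA2}. Ukai, Yang and Zhao \cite{UYZ} allowed a small difference between the temperatures of the body and of the stream. Esposito, Guo and Marra \cite{EGM} constructed slow flows at small Knudsen number and derived the Navier--Stokes system from them. We also refer to the monograph of Maslova \cite{M}. These results are perturbative, and they rest on the inversion of a linearized operator. For large data, Arkeryd and Nouri obtained stationary solutions in a slab \cite{AN95, AN00} and, with a kernel truncated at small velocities, in a bounded convex domain \cite{AN02}. For the incompressible Navier--Stokes equations, the three-dimensional exterior problem with large data was solved by Leray \cite{Leray} in 1933. To our knowledge, no counterpart of his theorem has been obtained for the Boltzmann equation, under any boundary condition.

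We prove such a counterpart for $0 \leq \a < 1$. One step draws on the work of Kawagoe \cite{K} on the incoming problem near equilibrium. He extends functions by zero, and combines velocity averaging in $x$ with the smoothing of the collision operator in $v$. This gives compactness with no condition on the curvature or the size of the domain. He also uses integration in $v$ to gain integrability in $x$. We use a nonlinear form of the first mechanism to construct approximate solutions. The main new difficulty is the condition at infinity. The only interior quantity controlled directly by the data is the entropy production, which vanishes on every Maxwellian, and so the state $M$ could be lost in the limit of large domains.

We need some notation to state the result. We write $\vv := 1 + |v|$, and $B_r(x_0)$ is the open ball with center $x_0$ and radius $r$, with $B_r := B_r(0)$. For a function $f \geq 0$ of $v$, let
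\[
a := f(v) f(v_*), \quad b := f(v') f(v_*'), \quad \ell := (a - b) \log \frac{a}{b},
\]
where $\ell$ is extended to $ab = 0$ by lower semicontinuity. The entropy production is
\[
D(f) := \frac{1}{4} \int \ell\,d\mu, \quad d\mu := w\,d\omega dv_* dv.
\]
Following DiPerna and Lions \cite{DL}, we call a measurable function $F \geq 0$ a \emph{renormalized solution with locally finite energy} of \eqref{BVP} if the following conditions hold.
\begin{enumerate}
\item[(a)] $|v|^2 F \in L^1((\O \cap B_r) \times \R^3)$ for all $r > 0$, and $F(x, \cdot) \in L^1(\R^3)$ for a.e.~$x$.
\item[(b)] $Q^\pm(F, F)/(1 + F)$ are integrable on bounded subsets of $\O \times \R^3$, and
\[
v \cdot \nabla_x \log(1 + F) = \frac{Q(F, F)}{1 + F}
\]
in the sense of distributions.
\item[(c)] The traces of $F$ belong to $L^1(\Gamma^\pm; d\xi)$, and $F = F_0 + \a \cR F$ a.e.~on $\Gamma^-$.
\end{enumerate}
By (b), on almost every characteristic line $F$ is locally absolutely continuous up to the boundary, both $Q^+$ and $Q^-$ are locally integrable, and the Boltzmann equation holds as an ordinary differential equation. This defines the traces in (c).

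\begin{theorem} \label{main theorem}
Let $\cO$ be a bounded convex domain with $C^1$ boundary, let $M$ be any Maxwellian and let $0 \leq \a < 1$. Suppose that $F_0 \geq 0$ and
\[
\int_{\Gamma^-} F_0 \left( 1 + |v|^2 + \log(1 + F_0) \right)\,d\xi < \infty.
\]
Then the problem \eqref{BVP} has a renormalized solution $F$ with locally finite energy such that
\begin{equation} \label{main:bounds}
\int_\O D(F)\,dx \leq C, \quad \int_{\O \cap B_r(x_0)} \int_{\R^3} |v|^2 F\,dvdx \leq C (r + r^3)
\end{equation}
for all $x_0 \in \R^3$ and $r > 0$. It tends to $M$ at infinity in the following two senses:
\begin{equation} \label{main:measure}
\left| \left\{ x \in \O \,\middle|\, \int_{\R^3} \vv |F(x, v) - M(v)|\,dv > \epsilon \right\} \right| < \infty \quad \mbox{for every } \epsilon > 0,
\end{equation}
\begin{equation} \label{main:lines}
\lim_{t \to \pm \infty} F(x + tv, v) = M(v) \quad \mbox{for a.e. } (x, v) \in \O \times \R^3.
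\end{equation}
\end{theorem}

Since $U$, $\rho_\infty$ and the size of $\cO$ are arbitrary, so are the Mach and Knudsen numbers. The case $F_0 = 0$ is included.

\begin{remark}
The theorem does not cover the impermeable wall $\a = 1$, which is the setting of the perturbative works \cite{EGM, UA1, UYZ}. We use $\a < 1$ only to obtain the entropy bound \eqref{est:entropy}. As in \cite{DL}, we prove neither uniqueness nor the local conservation laws. In contrast to \cite{DL}, condition (a) carries the weight $|v|^2$: the density is finite almost everywhere, but we do not prove that it is locally integrable.
\end{remark}

Let us outline the proof. We fix a constant $A_0$ such that
\[
W(v) := A_0 e^{-|v|} \geq e^4 M(v) \quad \mbox{for all } v \in \R^3.
\]
As in \cite{Leray}, we exhaust $\O$ by the domains $\O_j := \O \cap B_j$, where $j \geq 2$ is an integer with $\ol{\cO} \subset B_j$. The notation $n$, $d\xi$ is used on all of $\p \O_j$. We consider
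\begin{equation} \label{BVP_j}
\begin{cases}
v \cdot \nabla_x F_j = Q(f_j, f_j), \quad f_j := \min \{ F_j, jW \} &\mbox{ in } \O_j \times \R^3,\\
F_j = \Pi_j (F_0 + \a \cR f_j) &\mbox{ on } \Gamma^-,\\
F_j = M &\mbox{ for } x \in \p B_j,\ n \cdot v < 0,
\end{cases}
\end{equation}
where $\Pi_j G := \min \{ \max \{ G, M/j \}, jW \}$. The operator $Q$ itself is not modified.

There are four steps. In the first one we solve \eqref{BVP_j}. Let
\[
h(f) := f \log (f/M) - f + M \geq 0.
\]

\begin{lemma} \label{lem:existence}
The problem \eqref{BVP_j} has a solution such that
\begin{equation} \label{est:qualitative}
C_j^{-1} e^{-C_j/|v|} M \leq F_j \leq C_j (1 + |v|^{-1}) W
\end{equation}
for some constant $C_j$. With a constant $C_1$ independent of $j$, it satisfies
\begin{equation} \label{est:entropy}
\int_{\O_j} D(f_j)\,dx + \int_{\p \O_j \times \R^3} \left( h(f_j) + |v| (F_j - W)_+ \right)\,d\xi \leq C_1.
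\end{equation}
\end{lemma}

The second step concerns functions of $v$ only. We call $f$ \emph{admissible} if $f > 0$ a.e.~and $f/W$ is bounded; no constant will depend on this bound. The least eigenvalue of the momentum flux of $f$ is
\[
p(f) := \min_{\theta \in S^2} \int_{\R^3} (v \cdot \theta)^2 f\,dv.
\]
The next lemma controls the collision terms although the density does not appear in it. This is why no truncation at small velocities is needed.

\begin{lemma} \label{lem:collision}
Let $f$ be admissible, $D = D(f)$ and $p = p(f)$. If $0 \leq g \leq \min \{ f, W \}$ and $K \geq e$, then
\begin{equation} \label{est:loss}
\int_{\R^3} \nu_f\, g\,dv \leq C_2 \left( \frac{D}{\log K} + K^3 p^{4/3} \| g \|_{L^1}^{1/9} \right).
\end{equation}
For every $L \geq 1$,
\begin{equation} \label{est:exchange}
\int_{\{ f \leq W \}} \vv |Q(f, f)|\,dv \leq C_2 \left( L D + L D^{1/2} p^{2/3} + e^{-L/10} p^{4/3} \right).
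\end{equation}
The constant $C_2$ depends only on $A_0$.
\end{lemma}

The third step is the central one. For $0 < \eta \leq 1$ and $R > 0$, we detect the deviation from $M$ by
\[
\chi_{\eta, R}(f) := \one_{B_R}(v) \min \left\{ 1, \left( \frac{2}{\eta} \left| \log \frac{f}{M} \right| - 1 \right)_+ \right\}.
\]
We also put $p_0 := 1 + \int |v|^2 W\,dv$.

\begin{lemma} \label{lem:uniform}
There are constants $C_3$ and $C_{\eta, R}$, independent of $j$, $x_0$ and $r$, such that
\begin{gather}
\int_{\O_j \cap B_r(x_0)} \int_{\R^3} |v|^2 F_j\,dvdx \leq C_3 (r + r^3), \label{est:energy}\\
\int_{\O_j} (p(f_j) - p_0)_+^{3/2}\,dx + \int_{\O_j} \min \left\{ 1, \int_{\R^3} \vv (f_j - W)_+\,dv \right\}\,dx \leq C_3, \label{est:excess}\\
\| \chi_{\eta, R}(f_j) \|_{L^1(\O_j \times \R^3)} + \| v \cdot \nabla_x \chi_{\eta, R}(f_j) \|_{L^1(\O_j \times \R^3)} \leq C_{\eta, R}. \label{est:chi}
\end{gather}
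\end{lemma}

The reason behind Lemma \ref{lem:uniform} is isoperimetric. Suppose that the gas differs from $M$ on a set of volume $V$. Serre's compensated integrability \cite{Serre} shows that collisions must then change the distribution at a total rate of order $V^{2/3}$ at least. With bounded entropy production, they can do so only at a rate of order $V^{1/2}$, up to a logarithm.

In the fourth step we let $j \to \infty$.

\begin{lemma} \label{lem:limit}
A subsequence of $\{ f_j \}$ converges a.e.~in $\O \times \R^3$ to a renormalized solution $F$ of \eqref{BVP} with locally finite energy.
\end{lemma}

Theorem \ref{main theorem} follows from these lemmas. Indeed, Fatou's lemma gives \eqref{main:bounds}. It also shows that $\chi_{\eta, R}(F) \in L^1(\O \times \R^3)$ and that $\min \{ 1, \int \vv (F - W)_+\,dv \} \in L^1(\O)$. We have $|\min \{F, W \} - M| \leq W$ everywhere, and $|F - M| \leq 2 \eta M$ where $|\log (F/M)| \leq \eta$. Hence
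\begin{align*}
\int_{\R^3} \vv |F - M|\,dv \leq& \int_{\R^3} \vv (F - W)_+\,dv + C \int_{\R^3} \chi_{\eta, R}(F)\,dv\\
&+ C \eta + \int_{\{ |v| \geq R \}} \vv W\,dv.
\end{align*}
We choose $\eta$ and $R$ so that the second line is less than $\epsilon/2$, and Chebyshev's inequality gives \eqref{main:measure}. Next, $\chi_{\eta, R}(F)$ is a Lipschitz function of $\log(1 + F)$, uniformly in $v$. So $v \cdot \nabla_x \chi_{\eta, R}(F)$ is locally integrable, and it is integrable by \eqref{est:chi}. On almost every line, $\chi_{\eta, R}(F)$ and its derivative are therefore integrable, and $\chi_{\eta, R}(F)$ tends to $0$ at both ends. Taking $\eta = 1/k$ and $R = k$ for $k = 1, 2, \dots$, we obtain \eqref{main:lines}.

Several ideas in the proof come from earlier work. The use of the entropy production in place of the missing entropy bound is due to Arkeryd and Nouri \cite{AN95, AN00, AN02}. The comparison of the gain and loss terms is as in \cite{DL}, and the passage from the compactness of $Q^+$ to strong convergence goes back to Lions \cite{Lions}. Estimating the conservation defect of a truncated distribution by the entropy production, as we do in Lemma \ref{lem:good}, is familiar from hydrodynamic limits \cite{GSR}.

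The article is arranged as follows. Section \ref{sec:pre} collects elementary facts, and Section \ref{sec:VAL} contains the properties of velocity averages that we need. Lemmas \ref{lem:existence}, \ref{lem:collision}, \ref{lem:uniform} and \ref{lem:limit} are proved in Sections \ref{sec:existence}, \ref{sec:entropy}, \ref{sec:uniform} and \ref{sec:limit} respectively. The appendix proves the estimates on the geometry of collisions.

\section{Preliminaries} \label{sec:pre}

The letters $c$ and $C$ stand for positive constants which may depend on the data of Theorem \ref{main theorem}. Other dependences are indicated by subscripts or in the text.

\subsection{Estimates for collisions}

The measures $d\mu$ and $d\omega dv_* dv$ are invariant under each of the exchanges $v \leftrightarrow v_*$, $v' \leftrightarrow v_*'$ and $(v, v_*) \leftrightarrow (v', v_*')$; see \cite{Villani}. In particular, $Q^+$ is symmetric in its two arguments, $\int v\, Q(f, f)\,dv = 0$ whenever $f/W$ is bounded, and
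\begin{equation} \label{est:bilinear}
\| Q^+(f, g) \|_{L^1} \leq \| \vv f \|_{L^1} \| \vv g \|_{L^1}, \quad |\nu_f(v)| \leq \vv \| \vv f \|_{L^1}.
\end{equation}
We call a collision \emph{balanced} if both $|v'|^2$ and $|v_*'|^2$ lie between $\frac{3}{8} (|v|^2 + |v_*|^2)$ and $\frac{5}{8} (|v|^2 + |v_*|^2)$. For a balanced collision,
\begin{equation} \label{balanced}
\tfrac{3}{5} |v| \leq |v'|, |v_*'| \leq \tfrac{4}{5} |v| \quad \mbox{if } |v| \geq 10 \mbox{ and } |v_*| \leq 1.
\end{equation}

\begin{proposition} \label{prop:geometry}
In \textup{(1)} and \textup{(2)}, $v$ and $v_*$ are fixed and probabilities refer to $d\omega$.
\begin{enumerate}
\item Let $\theta \in S^2$ and $u \in \R^3$. With probability at least $1/2$, both $|(v' - u) \cdot \theta|$ and $|(v_*' - u) \cdot \theta|$ are at least $w/8$.
\item With probability at least $1/4$, the collision is balanced.
\item For every $v \in \R^3$ and every measurable set $S \subset \R^3$,
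\[
\int_{\R^3} \int_{S^2} W(v_*) \left( \one_S(v') + \one_S(v_*') \right) w\,d\omega dv_* \leq C |S|^{2/3}.
\]
\item For $s > 0$, we have $Q^+(e^{-s|\cdot|}, e^{-s|\cdot|})(v) \leq C_s \vv e^{-s|v|}$.
\end{enumerate}
\end{proposition}

The proof is postponed to the appendix.

\subsection{Properties of $\ell$}

\begin{proposition} \label{prop:ell}
Let $a, b > 0$, $K \geq 1$ and $t > 0$. Then
\begin{gather}
a \log K \leq \ell + K b, \quad b \log K \leq \ell + K a, \label{ell:Young}\\
|a - b| \leq \ell + 2 (a \ell)^{1/2}, \label{ell:CS}\\
\ell \geq t (1 - e^{-t}) \max \{ a, b \} \quad \mbox{if } |\log (a/b)| \geq t. \label{ell:gap}
\end{gather}
\end{proposition}

\begin{proof}
Young's inequality gives $a \log K \leq a \log(a/b) - a + Kb$, and $\ell - a \log(a/b) + a = b \log(b/a) + a \geq 0$. This proves \eqref{ell:Young}. Since the logarithmic mean is at most the maximum, $(a - b)^2 \leq \ell \max \{ a, b \} \leq \ell (\ell + ea)$, where we used \eqref{ell:Young} with $K = e$. This proves \eqref{ell:CS}. Finally, \eqref{ell:gap} is immediate from the definition of $\ell$.
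\end{proof}

\subsection{Properties of characteristics}

If $(z, v)$ runs over the incoming boundary of $\O_j$, the map $(z, v, t) \mapsto (z + tv, v)$ carries $d\xi dt$ to $dxdv$ \cite[Lemma 2.1]{CS}. A function $g$ such that $g$ and $v \cdot \nabla_x g$ are integrable is thus absolutely continuous on almost every characteristic. Traces, the chain rule and Green's formula are understood in this sense. Let
\[
\tau_-(x, v) := \inf \{ t > 0 \mid x - tv \notin \O \} \in [0, \infty].
\]
The convexity of $\cO$ enters only through the fact that molecules which hit the body come from infinity:
\begin{equation} \label{convexity}
\tau_-(z, v) = \infty \quad \mbox{for } (z, v) \in \Gamma^+.
\end{equation}

\section{Velocity averaging lemmas} \label{sec:VAL}

We begin with the compactness in $x$ and in $v$.

\begin{proposition} \label{prop:average}
Let $\O' \subset \R^3$ be open and $k > 0$. Suppose that $0 \leq g_m \leq kW$ on $\O' \times \R^3$ and that $\{ v \cdot \nabla_x g_m \}$ is equi-integrable on compact sets. Then there are a subsequence and a measurable function $g$ such that $g_m(x, \cdot) \to g(x, \cdot)$ weakly in $L^2(\R^3)$ for a.e.~$x \in \O'$.
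\end{proposition}

\begin{proof}
The $L^1$ averaging lemma of Golse, Lions, Perthame and Sentis \cite{GLPS} states the following. If $\{ g_m \}$ and $\{ v \cdot \nabla_x g_m \}$ are relatively weakly compact in $L^1(\R^3 \times \R^3)$ and $\psi \in C_c(\R^3)$, then $\{ \int g_m \psi\,dv \}$ is relatively compact in $L^1_{\rm loc}(\R^3)$. We apply it after multiplying $g_m$ by smooth cutoff functions. By a diagonal argument, the averages converge a.e.~in $\O'$, along a subsequence, for all $\psi$ in a countable dense subset of $L^2(\R^3)$. Since $g_m(x, \cdot)$ is bounded in $L^2(\R^3)$, the claim follows.
\end{proof}

\begin{proposition} \label{prop:gain}
Suppose that $0 \leq g_m \leq kW$ on $\R^3$ and $g_m \to g$ weakly in $L^2(\R^3)$. Then $Q^+(g_m, g_m) \to Q^+(g, g)$ in $L^1(\R^3)$, and $\nu_{g_m} \to \nu_g$ locally uniformly.
\end{proposition}

\begin{proof}
The functions $\nu_{g_m}$ converge pointwise and are uniformly Lipschitz. Since $g_m(v) g_m(v_*)$ converges weakly to $g(v) g(v_*)$, the gain terms converge as distributions. They are dominated by $C_k \vv W$ by Proposition \ref{prop:geometry} (4). The regularity theorem of Lions \cite{Lions}, in the form given by Bouchut and Desvillettes \cite{BD}, states for hard spheres that
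\[
\| \nabla_v Q^+(g, g) \|_{L^2(\R^3)} \leq C \| \vv^2 g \|_{L^2(\R^3)}^2.
\]
By the Rellich theorem, the convergence is strong.
\end{proof}

We turn to the gain of integrability. What matters is that the constant does not depend on $j$.

\begin{proposition} \label{prop:Serre}
Let $g \geq 0$ be a function on $\O_j \times \R^3$ such that $\vv^2 g$ and $\vv\, v \cdot \nabla_x g$ are integrable, and set
\[
\cN(g) := \int_{\O_j} \left| \int_{\R^3} v\, (v \cdot \nabla_x g)\,dv \right| dx + \int_{\p \O_j \times \R^3} |v| g\,d\xi.
\]
Then, with an absolute constant $C$,
\[
\| p(g) \|_{L^{3/2}(\O_j)} \leq C \cN(g), \quad \int_{\O_j \cap B_r(x_0)} \int_{\R^3} |v|^2 g\,dvdx \leq C r \cN(g).
\]
\end{proposition}

\begin{proof}
We may assume that $\cN(g) < \infty$. Let $P$ be the zero extension to $\R^3$ of the matrix $\int v \otimes v\, g\,dv$. By Green's formula, its row-wise divergence is a measure with total variation $\| \operatorname{div} P \| \leq \cN(g)$. Serre's theorem \cite{Serre} states that
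\[
\int_{\R^3} (\det P)^{1/2}\,dx \leq C \| \operatorname{div} P \|^{3/2}
\]
for every integrable, compactly supported field $P$ of positive semidefinite symmetric matrices whose divergence is a finite measure. As $p(g)^3 \leq \det P$, the first estimate follows.

The function $\psi(x) := (r^2 + |x - x_0|^2)^{1/2}$ is convex, $|\nabla \psi| \leq 1$, and $\nabla^2 \psi \geq (3r)^{-1} I$ on $B_r(x_0)$. The second estimate follows from $\int P : \nabla^2 \psi\,dx \leq \| \operatorname{div} P \|$.
\end{proof}

\section{Existence of approximate solutions} \label{sec:existence}

This section contains the proof of Lemma \ref{lem:existence}. The compactness that leads to the Fredholm alternative in \cite{K} leads here to Schauder's theorem.

\begin{proof}[Proof of Lemma \ref{lem:existence}]
By Proposition \ref{prop:geometry} (4), there is a constant $A_j$ such that
\[
Q^+(g, g) + jW \nu_g \leq A_j \vv W \quad \mbox{whenever } 0 \leq g \leq jW.
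\]
Consider the closed convex set
\[
\cC := \{ g \in L^1(\O_j \times \R^3) \mid 0 \leq g \leq jW,\ |v \cdot \nabla_x g| \leq A_j \vv W \}.
\]
For $g \in \cC$, we solve the ordinary differential equation
\[
v \cdot \nabla_x F = Q^+(g, g) - \nu_g \min \{ F, jW \}
\]
in two stages. We first solve it on the characteristics starting from $\p B_j$, with the initial value $M$. By \eqref{convexity}, this determines $F$ on $\Gamma^+$. We then solve it on the characteristics starting from $\Gamma^-$, with the initial value $\Pi_j (F_0 + \a \cR \min \{ F, jW \})$. All initial values lie between $M/j$ and $jW$, and the travel time is at most $2j/|v|$. Hence $F$ satisfies \eqref{est:qualitative}, and $\Phi g := \min \{ F, jW \}$ belongs to $\cC$.

Let $\{ g_m \} \subset \cC$. By Propositions \ref{prop:average} and \ref{prop:gain} and dominated convergence, a subsequence converges weakly to some $g \in \cC$ in such a way that $Q^+(g_m, g_m) \to Q^+(g, g)$ and $W \nu_{g_m} \to W \nu_g$ in $L^1(\O_j \times \R^3)$. Along a further subsequence, these coefficients converge in $L^1$ on almost every characteristic. So the solutions of the first stage converge uniformly on almost every characteristic. By dominated convergence, the initial values of the second stage converge a.e., and so do its solutions. Thus $\Phi g_m \to \Phi g$ in $L^1$. This shows that $\Phi$ is continuous and has a relatively compact range. Schauder's theorem gives a fixed point $f = f_j$, and the corresponding $F = F_j$ solves \eqref{BVP_j}.

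We now prove \eqref{est:entropy}. Let
\[
h_j(F) := \int_M^F \log \frac{\min \{ s, jW \}}{M}\,ds.
\]
It equals $h(F)$ when $F \leq jW$. Since $\log (W/M) \geq c \vv$, we have
\begin{equation} \label{est:hj}
h(f) + |v| (F - W)_+ \leq C h_j(F).
\end{equation}
The chain rule gives $v \cdot \nabla_x h_j(F) = Q(f, f) \log (f/M)$. By \eqref{est:qualitative}, the functions $Q^\pm(f, f) \log(f/M)$ are integrable, so the usual symmetrization is justified. We obtain
\begin{equation} \label{H_theorem}
\int_{\O_j} D(f)\,dx + \int_{\{ z \in \p \O_j,\ n \cdot v > 0 \}} h_j(F)\,d\xi = \int_{\Gamma^-} h(F)\,d\xi,
\end{equation}
and both sides are finite. The function $h$ is convex with its minimum at $M$, and $\Pi_j$ moves values towards $M$. Hence, on $\Gamma^-$,
\[
h(F) \leq (1 - \a) h \left( \frac{F_0}{1 - \a} \right) + \a h(\cR f).
\]
The first term on the right is integrable by assumption. We claim that, at a.e.~$z \in \p \O$,
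\begin{equation} \label{est:wall}
\int_{n \cdot v < 0} h(\cR f) |n \cdot v|\,dv \leq \int_{n \cdot v > 0} \left( h(f) + C \vv f \right) n \cdot v\,dv + C.
\end{equation}
By convexity it is enough to check $\iota = 0$ and $\iota = 1$. For $\iota = 0$, it holds because the specular reflection changes $\log M$ by at most $C|v|$. For $\iota = 1$, let $J := \int_{n \cdot v > 0} f\, n \cdot v\,dv$. The left hand side is at most $J \log J + CJ + C$, while Jensen's inequality gives $\int_{n \cdot v > 0} h(f)\, n \cdot v\,dv \geq J \log J - CJ$. This proves \eqref{est:wall}.

By Young's inequality, $t \vv f \leq h(f) + e^{t \vv} M$ for every $t > 0$. Taking $t$ large, we arrive at
\[
\int_{\Gamma^-} h(F)\,d\xi \leq \frac{1 + \a}{2} \int_{\Gamma^+} h(f)\,d\xi + C.
\]
Since $\a < 1$ and $h(f) \leq h_j(F)$, both sides of \eqref{H_theorem} are bounded independently of $j$. Together with \eqref{est:hj}, this gives \eqref{est:entropy}.
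\end{proof}

\section{Entropy production estimates} \label{sec:entropy}

Throughout this section, $f$ is an admissible function of $v$ with $D := D(f) < \infty$. We write
\[
\rho := \int_{\R^3} f\,dv, \quad p := p(f), \quad \Sigma := \{ v \in \R^3 \mid f(v) > W(v) \}.
\]

\subsection{Estimates for general states}

We first show that, when $p$ is small, collisions with a large relative speed produce entropy.

\begin{lemma} \label{lem:fast}
For $r > 0$ and $K \geq e$, we have
\begin{align}
\int_{\{ w \geq r \}} a \log \frac{Kw}{r}\,d\mu \leq& C \left( D + K p^2 r^{-3} \right), \label{est:fast1}\\
\int_{\{ w \geq 8r \}} a \log \frac{Kw}{r}\,d\mu \leq& C \left( D + K^3 p^4 \rho^{-2} r^{-7} \right). \label{est:fast2}
\end{align}
\end{lemma}

\begin{proof}
Let $\theta$ attain the minimum in the definition of $p$. The integrand in \eqref{est:fast1} does not depend on $\omega$. By Proposition \ref{prop:geometry} (1), we lose at most a factor $2$ if we keep only the collisions with $|v' \cdot \theta|, |v_*' \cdot \theta| \geq w/8$. On these we apply \eqref{ell:Young} with $Kw/r$ in place of $K$, and exchange $(v, v_*)$ with $(v', v_*')$ in the term containing $b$. The left hand side of \eqref{est:fast1} is then at most
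\[
8D + \frac{2K}{r} \iint_{\{ w \geq r,\ |v \cdot \theta| \geq w/8,\ |v_* \cdot \theta| \geq w/8 \}} w^2 f(v) f(v_*)\,dv_* dv.
\]
In this region $w^2 \leq 8^4 r^{-2} (v \cdot \theta)^2 (v_* \cdot \theta)^2$, which gives \eqref{est:fast1}.

If $D \geq K p^2 r^{-3}$, then \eqref{est:fast2} follows from \eqref{est:fast1}. Otherwise, \eqref{est:fast1} shows that $\int_{\{ w \geq r \}} a\,d\mu \leq C K p^2 r^{-3}$. So there is a point $u \in \R^3$ with
\[
m := \int_{\{ |v - u| \geq r \}} |v - u| f\,dv \leq C K p^2 \rho^{-1} r^{-3}.
\]
We repeat the argument, now keeping the collisions with $|v' - u|, |v_*' - u| \geq w/8$. After the exchange we have $|v - u|, |v_* - u| \geq r$ and $w^2 \leq 64 |v - u| |v_* - u|$. Hence the left hand side of \eqref{est:fast2} is at most $8D + 128 K m^2/r$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:collision}]
We shall use the inequality
\begin{equation} \label{est:slow}
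w\, \one_{\{ w < s \}} \leq s^{7/2} w^{-5/2}, \quad s > 0.
\end{equation}
Since $0 \leq g \leq A_0$, we have $\int w^{-5/2} g\,dv \leq C \| g \|_{L^1}^{1/6}$ for all $v_*$. We split the integral $\iint w\, g(v) f(v_*)\,dv_* dv$ at $w = 8r$. By \eqref{est:slow} and \eqref{est:fast2},
\[
\int_{\R^3} \nu_f\, g\,dv \leq C \left( \rho r^{7/2} \| g \|_{L^1}^{1/6} + \frac{D}{\log K} + \frac{K^3 p^4}{(\rho r^{7/2})^2} \right).
\]
For $g \neq 0$, the choice $\rho r^{7/2} = p^{4/3} \| g \|_{L^1}^{-1/18}$ gives \eqref{est:loss}.

Next, by \eqref{ell:CS}, the Cauchy--Schwarz inequality and \eqref{est:loss} with $K = e$,
\[
\int_{\Sigma^c} |Q(f, f)|\,dv \leq 4D + 4 D^{1/2} \left( \int_{\Sigma^c} \nu_f f\,dv \right)^{1/2} \leq C \left( D + D^{1/2} p^{2/3} \right).
\]
This bounds the part $|v| \leq L$ of the integral in \eqref{est:exchange}. The remaining part is at most the integral of $\vv (a + b)\,d\mu$ over the collisions with $v \in \Sigma^c$ and $|v| > L$. To estimate it, we define $r$ and $K$ by
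\[
\rho r^{7/2} = e^{L/5} p^{4/3}, \quad K = e^{1 + L/10},
\]
and we divide these collisions into two classes.

In the first class, $w \geq 8r e^{(|v| - L)/10}$. Then $w \geq 8r$ and $\vv \leq 10 \log (Kw/r)$. By symmetry, \eqref{est:fast2} also holds with $b$ in place of $a$. So the contribution of this class is at most $C (D + e^{-L/10} p^{4/3})$.

In the second class, $w < 8r e^{(|v| - L)/10}$. By \eqref{ell:Young}, we have $\vv (a + b) \leq C (\ell + e^{|v|/10} a)$. We use $f(v) \leq W(v)$ and \eqref{est:slow} with $s = 8r e^{|v|/10}$. The contribution of this class is at most
\[
CD + C \rho r^{7/2} \sup_{v_*} \int_{\{ |v| > L \}} e^{-\frac{11}{20} |v|} w^{-5/2}\,dv \leq CD + C e^{L/5 - L/2} p^{4/3}.
\]
This proves \eqref{est:exchange}.
\end{proof}

The following lemma excludes concentration in $v$. It will be used in Section \ref{sec:limit}.

\begin{lemma} \label{lem:concentration}
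Let $A \geq 1$. As $k \to \infty$, we have $\int \vv (f - kW)_+\,dv \to 0$, uniformly over admissible $f$ with
\[
\int_{\R^3} |v|^2 f\,dv + D(f) \leq A, \quad \int_{\R^3} \min \{ f, W \}\,dv \geq \frac{1}{A}.
\]
\end{lemma}

\begin{proof}
The part $|v| \geq R$ of the integral is at most $2A/R$ for $R \geq 1$. So we fix $R$ and consider $v \in B_R$. The function $g := \min \{ f, W \}$ is bounded and has mass at least $1/A$. Hence the measure $g(v_*) w\,d\omega dv_*$ has mass at least $c_A > 0$.

For $\lambda \geq 2$, the energy bound gives $|\{ f > \lambda \}| \leq C_A \lambda^{-3/5}$. We discard the collisions for which $f(v_*) < 1/\lambda$, $f(v') > \lambda$ or $f(v_*') > \lambda$. By Proposition \ref{prop:geometry} (3), their measure is at most
\[
\int_{\R^3} (R + |v_*|) \min \{ W(v_*), 1/\lambda \}\,dv_* + C_A \lambda^{-2/5},
\]
which is less than $c_A/2$ when $\lambda$ is large in terms of $A$ and $R$. If $f(v) > \lambda^4$, the remaining collisions satisfy $a/b \geq \lambda$, and \eqref{ell:gap} gives $\ell \geq \frac{1}{2} f(v) g(v_*) \log \lambda$. Therefore
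\[
\int_{B_R \cap \{ f > \lambda^4 \}} f\,dv \leq \frac{16 A}{c_A \log \lambda}.
\]
Since $W$ is bounded below on $B_R$, the lemma follows.
\end{proof}

\subsection{Estimates for states close to $M$}

Here closeness is meant in measure only. For $R \geq 10$ and $\eta > 0$, let
\[
S_\eta := \{ v \in B_R \mid |\log (f/M)| > \eta \}.
\]

\begin{lemma} \label{lem:coercive}
There is a constant $\kappa_R \in (0, 1]$ with the following property. If $0 < \eta \leq 1$ and $|S_\eta| \leq \kappa_R$, then
\[
\int_{S_{4\eta}} (1 + f)\,dv \leq C_R\, \eta^{-2} D.
\]
\end{lemma}

\begin{proof}
Fix $v \in S_{4\eta}$. By Proposition \ref{prop:geometry} (2), the balanced collisions with $v_* \in B_1$ have measure at least $\pi/4$ with respect to $w\,d\omega dv_*$. For all of them, $v', v_*' \in B_R$. By Proposition \ref{prop:geometry} (3), those for which one of $v_*$, $v'$, $v_*'$ lies in $S_\eta$ have measure at most $(R + 1) \kappa_R + C \kappa_R^{2/3}$. We choose $\kappa_R$ so that this is less than $\pi/8$.

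Since $M(v) M(v_*) = M(v') M(v_*')$, the remaining collisions satisfy $|\log (a/b)| \geq \eta$. They also satisfy $a \geq c f(v)$ and $b \geq c_R$. By \eqref{ell:gap}, $\ell \geq c_R \eta^2 (1 + f(v))$, and we integrate this inequality.
\end{proof}

Unlike \eqref{est:exchange}, the next estimate is linear in $D$. It can therefore be integrated over a region of arbitrarily large volume.

\begin{lemma} \label{lem:good}
There are constants $R_0 \geq 10$ and $\delta > 0$ with the following property. If $R \geq R_0$, $|S_1| \leq \kappa_R$, $D \leq \delta$ and $p \leq p_0$, then
\[
\int_\Sigma \vv f\,dv + \left| \int_{\Sigma^c} v\, Q(f, f)\,dv \right| \leq C_R D.
\]
\end{lemma}

\begin{proof}
Constants without a subscript do not depend on $R$ or $\delta$. Let $\ol{W} := e^{|v|/10} W$ and
\[
N_1 := \int_\Sigma \vv f\,dv, \quad N_2 := \int_\Sigma \vv^2 \min \{ f, \ol{W} \}\,dv.
\]
Both are finite. Since $W \geq e^4 M$, we have $\Sigma \cap B_R \subset S_4$. By Lemma \ref{lem:coercive}, the region $|v| < R$ contributes at most $C_R D$ to $N_1$ and $N_2$.

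We first estimate $N_1$. The set $H := B_1 \setminus S_1$ has measure at least $3$, and $f \geq c$ on $H$. We apply \eqref{est:fast1} with $K = e$ and $r = R/4$, and restrict its left hand side to $v_* \in H$ and $|v| \geq R/2$. This gives
\begin{equation} \label{est:tail}
\int_{\{ |v| \geq R/2 \}} \vv f\,dv \leq C (\delta + R^{-3}).
\end{equation}
Let $\cA$ be the set of balanced collisions with $v \in \Sigma \setminus B_R$ and $v_* \in H$. Let $\cA_0$ be its subset where $v', v_*' \in \Sigma^c$, and let $\cA_1 := \cA \setminus \cA_0$. On $\cA_0$, \eqref{balanced} yields
\[
\frac{a}{b} \geq \frac{c W(v)}{W(v') W(v_*')} \geq c e^{|v|/5} \geq e^{|v|/10}
\]
if $R_0$ is large. Hence, by \eqref{ell:gap},
\begin{equation} \label{est:A0}
\int_{\cA_0} |v|\, a\,d\mu \leq CD.
\end{equation}
On $\cA_1$, one of $v'$, $v_*'$ lies in $\Sigma$, and both have length at least $R/2$. We use $a \leq \ell + eb$, the symmetry of $d\mu$ and \eqref{est:tail} to get
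\[
\int_{\cA_1} a\,d\mu \leq 4D + 2e N_1 \int_{\{ |v| \geq R/2 \}} \vv f\,dv \leq 4D + C (\delta + R^{-3}) N_1.
\]
By Proposition \ref{prop:geometry} (2), $N_1 \leq C_R D + C \int_\cA a\,d\mu$. Taking $\delta$ small and $R_0$ large, we obtain $N_1 \leq C_R D$.

We next estimate $N_2$. In the same way,
\[
N_2 \leq C_R D + C \int_{\cA_0} |v|\, a\,d\mu + C \int_{\cA_1} |v| \ol{W}(v)\,d\mu.
\]
By \eqref{balanced}, we have $w |v| \ol{W}(v) \leq C W(v') e^{-|v_*'|/20}$ on $\cA$, and the same holds with $v'$ and $v_*'$ exchanged. By the symmetry of $d\omega dv_* dv$, the last integral is at most $C \int_\Sigma W\,dv \leq C N_1$. With \eqref{est:A0}, this gives $N_2 \leq C_R D$.

Finally we treat the momentum. Let $\Sigma_2 := \{ f > \ol{W} \} \subset \Sigma$, $f_2 := f \one_{\Sigma_2}$ and $f_1 := f - f_2 \leq \ol{W}$. On $\Sigma^c$,
\begin{equation} \label{decomposition}
Q(f, f) = Q(f_1, f_1) - \nu_{f_2} f + Q^+(f_2, f + f_1).
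\end{equation}
For the first term, we use $\int v\, Q(f_1, f_1)\,dv = 0$ and
\[
Q^+(f_1, f_1) \leq Q^+(W, W) + 2 Q^+(f_1 \one_\Sigma, \ol{W}).
\]
By Proposition \ref{prop:geometry} (4) and the inequality $w |v'| \leq (|v| + |v_*|)^2$,
\[
\left| \int_{\Sigma^c} v\, Q(f_1, f_1)\,dv \right| \leq \int_\Sigma |v| |Q(f_1, f_1)|\,dv \leq C \int_\Sigma \vv^2 (W + f_1)\,dv \leq C N_2.
\]
For the second term, $\int_{\Sigma^c} |v| \nu_{f_2} f\,dv \leq C N_1$. The third term is at most $2 Q^+(f_2, f)$. By \eqref{ell:Young}, $|v| b \leq 10 (\ell + e^{|v|/10} a)$. Moreover, $e^{|v|/10} f(v) \leq \ol{W}(v)$ on $\Sigma^c$, and $f \leq \ol{W} + f \one_\Sigma$ everywhere. Hence
\begin{align*}
\int_{\Sigma^c} |v| Q^+(f_2, f)\,dv \leq& 40 D + 10 \int \ol{W}(v) \left( \ol{W} + f \one_\Sigma \right)(v_*)\, \one_{\Sigma_2}(v')\,d\mu\\
\leq& 40 D + 10 \int_{\Sigma_2} Q^+(\ol{W}, \ol{W})\,dv + C N_1.
\end{align*}
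On $\Sigma_2$, Proposition \ref{prop:geometry} (4) gives $Q^+(\ol{W}, \ol{W}) \leq C \vv f$. Thus the three terms in \eqref{decomposition} contribute at most $C (D + N_1 + N_2) \leq C_R D$.
\end{proof}

\section{Estimates uniform in the domain} \label{sec:uniform}

We now combine the estimates of Section \ref{sec:entropy} with Proposition \ref{prop:Serre}.

\begin{proof}[Proof of Lemma \ref{lem:uniform}]
It is enough to treat $R \geq R_0$. In this proof, constants may depend on $R$ but not on $j$ or $\eta$. We write $F = F_j$, $f = f_j$, $Q = Q(f, f)$ and $G := (F - W)_+$. For a.e.~$x$ the function $f(x, \cdot)$ is admissible, and we denote the corresponding sets of Section \ref{sec:entropy} by $\Sigma(x)$ and $S_\eta(x)$. Define
\begin{align*}
E_\eta :=& \{ x \in \O_j \mid |S_\eta(x)| > \kappa_R \},\\
E :=& E_1 \cup \{ x \in \O_j \mid D(f) > \delta \} \cup \{ x \in \O_j \mid p(G) > 1 \},\\
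Z :=& 2 + \int_E \int_{\Sigma(x)^c} \vv |Q|\,dvdx.
\end{align*}
The number $Z$ is finite, since $f \leq jW$ and $\O_j$ is bounded. From $f \leq G + W$ we get
\begin{equation} \label{est:pf}
p(f) \leq p(G) + p_0 - 1.
\end{equation}
Hence Lemma \ref{lem:good} applies at a.e.~$x \notin E$. We shall estimate everything by $Z$, and then estimate $Z$ by a smaller power of itself.

\medskip
\noindent\textit{Step 1. The excess $G$.}
Since $j \geq 2$, the sets $\{ F > W \}$ and $\{ f > W \}$ coincide, and $v \cdot \nabla_x G = \one_\Sigma Q$. By the conservation of momentum,
\[
\int_{\R^3} v\, (v \cdot \nabla_x G)\,dv = - \int_{\Sigma(x)^c} v\, Q\,dv.
\]
We integrate the absolute value of this identity, using the definition of $Z$ on $E$ and Lemma \ref{lem:good} outside $E$. With \eqref{est:entropy}, we obtain $\cN(G) \leq CZ$. By Proposition \ref{prop:Serre},
\begin{equation} \label{est:G}
\int_{\O_j} p(G)^{3/2}\,dx \leq C Z^{3/2}, \quad \int_{\O_j \cap B_r(x_0)} \int_{\R^3} |v|^2 G\,dvdx \leq C r Z.
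\end{equation}

\medskip
\noindent\textit{Step 2. The volume of $E_\eta$.}
Let $0 < \eta \leq 1$ and $\chi := \chi_{\eta, R}(f)$, so that $\one_{S_\eta} \leq \chi \leq \one_{S_{\eta/2}}$. We apply Lemma \ref{lem:coercive}, with $\eta/8$ in place of $\eta$, at the points outside $E_{\eta/8}$. This gives
\begin{equation} \label{est:S}
\| \chi \|_{L^1} \leq \int_{\O_j} |S_{\eta/2}(x)|\,dx \leq C \left( |E_{\eta/8}| + \eta^{-2} \right).
\end{equation}
The function $v \cdot \nabla_x \chi$ vanishes a.e.~outside $S_{\eta/2} \setminus S_\eta$. On this set we have $F = f$ and $c \leq f \leq eM \leq W$, so that $|v \cdot \nabla_x \chi| \leq C \eta^{-1} |Q|$. If $x \notin E$, then $\nu_f \leq C$ on $B_R$ by Lemma \ref{lem:good}, and \eqref{ell:CS} yields
\[
\int_{S_{\eta/2}(x) \setminus S_\eta(x)} |Q|\,dv \leq C \left( D(f) + D(f)^{1/2} |S_{\eta/2}(x)|^{1/2} \right).
\]
The integral of the left hand side over $E$ is at most $Z$. By the Cauchy--Schwarz inequality, \eqref{est:entropy} and \eqref{est:S}, it follows that
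\begin{equation} \label{est:dchi}
\| v \cdot \nabla_x \chi \|_{L^1} \leq C \eta^{-2} \left( Z + |E_{\eta/8}|^{1/2} \right).
\end{equation}
Since $\chi \leq C \eta^{-2} h(f)$, the boundary term of $\cN(\chi)$ is at most $C \eta^{-2}$.

A subset of $B_R$ with measure larger than $\kappa_R$ has at least half of its measure outside any slab $\{ |v \cdot \theta| \leq c \}$, if $c$ is small. Hence $p(\chi) \geq c$ on $E_\eta$. Proposition \ref{prop:Serre}, applied to $\chi$, now gives
\[
|E_\eta|^{2/3} \leq C \eta^{-2} \left( Z + |E_{\eta/8}|^{1/2} \right), \quad 0 < \eta \leq 1.
\]
The number $\Theta := \sup_{0 < \eta \leq 1} \eta^{12} |E_\eta|$ is finite, because $\O_j$ is bounded. Multiplying the last inequality by $\eta^8$, we obtain $\Theta^{2/3} \leq C (Z + \Theta^{1/2})$. Therefore
\begin{equation} \label{est:E}
|E_\eta| \leq C \eta^{-12} Z^{3/2}, \quad 0 < \eta \leq 1.
\end{equation}

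\medskip
\noindent\textit{Step 3. The bound for $Z$.}
By \eqref{est:entropy}, \eqref{est:G} and \eqref{est:E}, we have $|E| \leq C Z^{3/2}$. With \eqref{est:pf}, this gives
\[
\int_E p(f)^{4/3}\,dx \leq C \left( |E| + \int_{\O_j} p(G)^{3/2}\,dx \right) \leq C Z^{3/2}.
\]
We integrate \eqref{est:exchange} over $E$. By the Cauchy--Schwarz inequality and \eqref{est:entropy},
\[
Z \leq C \left( L Z^{3/4} + e^{-L/10} Z^{3/2} \right) \quad \mbox{for all } L \geq 1.
\]
For $L = 15 \log Z$, this reads $Z \leq C Z^{3/4} \log Z$. Hence $Z \leq C$.

Now \eqref{est:chi} follows from \eqref{est:S}, \eqref{est:dchi} and \eqref{est:E}. For the other two estimates we take $R = R_0$. The estimate \eqref{est:energy} and the bound for the first term in \eqref{est:excess} follow from \eqref{est:G} and \eqref{est:pf}. By Lemma \ref{lem:good}, the second term in \eqref{est:excess} is at most $|E| + C \int_{\O_j} D(f)\,dx \leq C$.
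\end{proof}

\section{Passage to the limit} \label{sec:limit}

It remains to prove Lemma \ref{lem:limit}. Let $\Lambda_R := (\O \cap B_R) \times B_R$ and $Q_j^\pm := Q^\pm(f_j, f_j)$. The word ``locally'' means on each $\Lambda_R$, where only indices $j > R$ are considered. We pass to subsequences without changing the notation.

\begin{proof}[Proof of Lemma \ref{lem:limit}]
\textit{Step 1. Equi-integrability.}
Let $\cS \subset \Lambda_R$ be measurable. On $\Lambda_R$, we have $f_j/(1 + f_j) \leq C_R \min \{ f_j, W \}$. By \eqref{est:excess}, $p(f_j)^{4/3}$ is bounded in $L^{9/8}(\O \cap B_R)$. We integrate \eqref{est:loss} in $x$ with $g = \one_\cS \min \{ f_j, W \}$. By H\"older's inequality,
\[
\int_\cS \frac{Q_j^-}{1 + f_j}\,dxdv \leq \frac{C_R}{\log K} + C_R K^3 \left( \int_\cS \min \{ f_j, W \}\,dxdv \right)^{1/9}.
\]
By \eqref{ell:Young} and \eqref{est:entropy}, we also have
\[
\int_\cS \frac{Q_j^+}{1 + f_j}\,dxdv \leq \frac{4 C_1}{\log K'} + K' \int_\cS \frac{Q_j^-}{1 + f_j}\,dxdv.
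\]
Here $K, K' \geq e$ are arbitrary. So there is a finite nondecreasing function $m_R$, with $m_R(s) \to 0$ as $s \to 0$, such that
\begin{equation} \label{est:equi}
\int_\cS \frac{Q_j^+ + Q_j^-}{1 + f_j}\,dxdv \leq m_R \left( \int_\cS \min \{ f_j, W \}\,dxdv \right).
\end{equation}
In particular, the functions $Q_j^\pm/(1 + f_j)$ are locally equi-integrable.

\medskip
\noindent\textit{Step 2. Convergence of the coefficients.}
For $k = 1, 2, \dots$ and $j > k$, let $g_j^k := \min \{ f_j, kW \}$. Then $|v \cdot \nabla_x g_j^k| \leq C_k (Q_j^+ + Q_j^-)/(1 + f_j)$. By Proposition \ref{prop:average} and a diagonal argument, we may assume that $g_j^k(x, \cdot) \to g^k(x, \cdot)$ weakly in $L^2(\R^3)$ for a.e.~$x \in \O$ and all $k$. The functions $g^k$ increase with $k$, and we define
\[
F := \lim_{k \to \infty} g^k.
\]
By \eqref{est:energy}, $|v|^2 F$ is integrable on $(\O \cap B_r) \times \R^3$ for all $r$. Let $\O^{\rm vac}$ be the set of those $x$ for which $g^1(x, \cdot) = 0$, and let $\O^{\rm gas} := \O \setminus \O^{\rm vac}$.

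Since $g^k \leq k g^1$, we have $F = 0$ on $\O^{\rm vac} \times \R^3$. By \eqref{est:equi},
\begin{equation} \label{conv:vac}
\frac{Q_j^\pm}{1 + f_j} \to 0 \quad \mbox{locally in } L^1 \mbox{ on } \O^{\rm vac} \times \R^3.
\end{equation}

On $\O^{\rm gas}$, we consider $I_j(x) := \int |v|^2 f_j\,dv + D(f_j)$, which is bounded in $L^1(\O \cap B_R)$ for each $R$. Fix $x \in \O^{\rm gas}$ at which the weak convergences hold, and consider any subsequence along which $I_j(x)$ is bounded. By Fatou's lemma, such a subsequence exists for a.e.~$x$. Since $\int g_j^1\,dv \to \int g^1\,dv > 0$, Lemma \ref{lem:concentration} shows that $\| \vv (f_j - g_j^k) \|_{L^1(\R^3)} \to 0$ as $k \to \infty$, uniformly along this subsequence. It follows that $\vv F(x, \cdot) \in L^1(\R^3)$, so that $F$ satisfies condition (a). By Proposition \ref{prop:gain} and \eqref{est:bilinear}, it also follows that
\[
\Delta_j(x) := \| Q_j^+ - Q^+(F, F) \|_{L^1(\R^3)} + \| \nu_{f_j} - \nu_F \|_{L^\infty(B_R)} \to 0
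\]
along the subsequence. Thus, for each $A$, we have $\Delta_j \one_{\{ I_j \leq A \}} \to 0$ a.e.~in $\O^{\rm gas}$. The set $\{ I_j > A \} \cap B_R$ has measure at most $C_R/A$. We conclude that
\begin{equation} \label{conv:gas}
Q_j^+ \to Q^+(F, F), \quad \nu_{f_j} \to \nu_F \quad \mbox{locally in measure on } \O^{\rm gas} \times \R^3.
\end{equation}

\medskip
\noindent\textit{Step 3. Monotonicity.}
Let $u_j := \log (1 + f_j)$ and
\[
q_j := v \cdot \nabla_x u_j = \one_{\{ F_j < jW \}} \frac{Q_j^+ - Q_j^-}{1 + f_j}, \quad \Psi(s) := \frac{Q^+(F, F) - \nu_F\, s}{1 + s}.
\]
For a.e.~$(x, v)$, the function $\Psi$ is continuous and nonincreasing in $s \geq 0$. By \eqref{est:energy}, the measure of $\{ F_j \geq jW \} \cap \Lambda_R$ tends to $0$. Hence \eqref{conv:vac} and \eqref{conv:gas} imply that
\begin{equation} \label{conv:q}
q_j - \Psi(f_j) \to 0 \quad \mbox{locally in measure on } \O \times \R^3.
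\end{equation}
Let $\zeta := \min \{ 1, |u_j - u_l| \}$. By the monotonicity of $\Psi$,
\[
(v \cdot \nabla_x \zeta)_+ \leq \min \left\{ |q_j| + |q_l|,\ |q_j - \Psi(f_j)| + |q_l - \Psi(f_l)| \right\}.
\]
The first entry is locally equi-integrable, and the second tends to $0$ in measure. By Vitali's theorem,
\begin{equation} \label{conv:zeta}
\| (v \cdot \nabla_x \zeta)_+ \|_{L^1(\Lambda_R)} \to 0 \quad \mbox{as } j, l \to \infty, \mbox{ for every } R.
\end{equation}

\medskip
\noindent\textit{Step 4. Characteristics coming from infinity.}
Let $\cV$ be the set of $(x, v) \in \Lambda_R$ with $\tau_-(x, v) = \infty$ and $|v| > 1/R$. We integrate $v \cdot \nabla_x \zeta$ from $x - tv$ to $x$ and average over $0 < t < t_0$. For large $j$ and $l$, this gives
\[
\int_\cV \zeta\,dxdv \leq \frac{1}{t_0} \int_0^{t_0} \int_\cV \zeta(x - tv, v)\,dxdvdt + t_0 \| (v \cdot \nabla_x \zeta)_+ \|_{L^1(\Lambda_{R + t_0 R})}.
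\]
For $|v| < R$, we have $\zeta \leq 2\eta + \chi_{\eta, R}(f_j) + \chi_{\eta, R}(f_l)$. A characteristic with $|v| > 1/R$ spends a time at most $2R^2$ in $B_R$. So, by \eqref{est:chi}, the first term on the right is at most
\[
2 \eta |\cV| + \frac{4 R^2 C_{\eta, R}}{t_0}.
\]
We let $j, l \to \infty$, then $t_0 \to \infty$, and finally $\eta \to 0$. It follows that $\{ u_j \}$, and hence $\{ f_j \}$, converges locally in measure on $\{ \tau_- = \infty \}$. The limit of $f_j$ is $F$, because its minimum with $kW$ is $g^k$ for each $k$.

The functions $u_j$ are locally bounded in $L^2$, since $u_j^2 \leq C f_j^{1/2} \leq C (|v|^2 f_j + |v|^{-2})$. By \eqref{conv:q} and Vitali's theorem,
\begin{equation} \label{conv:final}
u_j \to \log (1 + F), \quad v \cdot \nabla_x u_j \to \Psi(F) = \frac{Q(F, F)}{1 + F} \quad \mbox{locally in } L^1
\end{equation}
on the set $\{ \tau_- = \infty \}$.

\medskip
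\noindent\textit{Step 5. Characteristics coming from the body.}
By \eqref{convexity} and \eqref{conv:final}, along a subsequence, the traces of $f_j$ converge to that of $F$ a.e.~on $\Gamma^+$. By \eqref{est:entropy}, the functions $f_j/M$ are equi-integrable with respect to the finite measure $M d\xi$. Hence $f_j \to F$ in $L^1(\Gamma^+; d\xi)$. The operator $\cR$ is bounded from $L^1(\Gamma^+; d\xi)$ to $L^1(\Gamma^-; d\xi)$, and so
\begin{equation} \label{conv:wall}
f_j = \Pi_j (F_0 + \a \cR f_j) \to F_0 + \a \cR F \quad \mbox{in } L^1(\Gamma^-; d\xi).
\end{equation}
We integrate $v \cdot \nabla_x \zeta$ along the characteristics starting from $\Gamma^-$, and use \eqref{conv:zeta} and \eqref{conv:wall}. This shows that $f_j$ converges locally in measure on $\{ \tau_- < \infty \}$ as well. As before, the limit is $F$. So \eqref{conv:final} holds on all of $\O \times \R^3$, and a subsequence of $\{ f_j \}$ converges a.e.

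The functions $Q^\pm(F, F)/(1 + F)$ vanish on $\O^{\rm vac} \times \R^3$. On $\O^{\rm gas} \times \R^3$ they are locally integrable by \eqref{est:equi}, \eqref{conv:gas} and Fatou's lemma. Together with \eqref{conv:final}, this proves condition (b). Finally, \eqref{conv:final} implies the convergence of the traces on $\Gamma^-$, and condition (c) follows from \eqref{conv:wall}.
\end{proof}

\appendix

\section{Estimates for collisions}

Here we prove Proposition \ref{prop:geometry}. We recall that $\omega \cdot \theta$ is uniformly distributed on $[-1, 1]$ for every $\theta \in S^2$.

(1) Each of $(v' - u) \cdot \theta$ and $(v_*' - u) \cdot \theta$ is uniformly distributed on an interval of length $w$. So each of them lies in $(-w/8, w/8)$ with probability at most $1/4$.

(2) Let $s := |v|^2 + |v_*|^2$. Then $|v'|^2 = s/2 + (w/2) (v + v_*) \cdot \omega$ and $|v_*'|^2 = s - |v'|^2$. Thus $|v'|^2$ is uniformly distributed on a possibly degenerate subinterval of $[0, s]$ with center $s/2$. It is within $s/8$ of the center with probability at least $1/4$.

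(3) For fixed $v$ and a function $\varphi \geq 0$, Carleman's representation \cite{Villani} reads
\[
\int_{\R^3} \int_{S^2} \varphi(v', v_*')\, w\,d\omega dv_* = \frac{1}{\pi} \int_{\R^3} \frac{1}{|v - v'|} \int_{v + (v' - v)^\perp} \varphi(v', v_*')\,dv_*'\,dv',
\]
where the inner integral is taken with respect to the area. As $v_*'$ runs over this plane, $v_* = v' + v_*' - v$ runs over a parallel one. The integrals of $W$ over planes are uniformly bounded, and $\int_S |v - v'|^{-1}\,dv' \leq C |S|^{2/3}$. This bounds the term with $\one_S(v')$. The other term is equal to it, by the change $\omega \mapsto -\omega$.

(4) The conservation of energy gives
\[
|v'| + |v_*'| \geq (|v|^2 + |v_*|^2)^{1/2} + \tfrac{1}{2} \min \{ |v'|, |v_*'| \}.
\]
The part of a sphere inside $B_t$ has area at most $4 \pi t^2$, while the sphere described by $v'$ has area $\pi w^2$. Hence $\int_{S^2} e^{-s|v'|/2}\,d\omega \leq C_s w^{-2}$, and the same holds for $v_*'$. The mean of $w^{-1}$ over the sphere $|v_*| = t$ is at most $1/t$. Therefore
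\begin{align*}
Q^+(e^{-s|\cdot|}, e^{-s|\cdot|})(v) \leq& C_s \int_{\R^3} w^{-1} e^{-s (|v|^2 + |v_*|^2)^{1/2}}\,dv_*\\
\leq& C_s \int_0^\infty t\, e^{-s (|v|^2 + t^2)^{1/2}}\,dt \leq C_s \vv e^{-s|v|}.
\end{align*}

\end{document}
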